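# Matrix denoising at extensive rank: a variational formula and the threshold for optimality of spectral shrinkage

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the denoising of a matrix $XX^\top$ or $UV^\top$ whose factors have independent non-Gaussian entries and whose rank is proportional to the dimension. We prove an exact variational formula for the mutual information. It holds at every signal-to-noise ratio, with arbitrary noise variance profiles and missing entries. The prior enters only through one explicit scalar function, and the rest of the formula is a Gaussian model. We deduce the conjectured denoising–factorization transition: spectral shrinkage is asymptotically Bayes optimal below a positive threshold and suboptimal above it, and the factors become recoverable, discontinuously, at the same threshold. We also show that the conjectured mean-field formula above the threshold is not exact, and we prove the rank-one formula for every growing sublinear rank.

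## 1. Introduction

Singular value shrinkage is the standard matrix denoiser [2]. For signals of fixed rank, Leeb [1] adapted it to weighted losses, heteroscedastic noise and missing data, and showed that it can be beaten by exploiting structure in the singular vectors. Two questions lie behind such results. What is the best performance among *all* estimators? When does shrinkage attain it?

We study these questions when the rank grows with the dimension. The basic model is
$$Y=\sqrt{\lambda/N}\,XX^\top+Z. \tag{1.1}$$
Here $X\in\mathbb R^{N\times M}$ has i.i.d. entries of law $P$, and $Z$ is symmetric with independent entries $Z_{ij}\sim\mathcal N(0,1+\delta_{ij})$, $i\le j$. All priors are sub-Gaussian with mean $0$ and variance $1$.

### Previous results

* For fixed $M$, the limiting mutual information is known [3, 4].
* For $M=N^a$ with $a<1$, Pourkamali, Barbier and Macris [5] predicted that the rank-one formula still holds, and they asked about all $M=o(N)$. This was proved for $M=o(\sqrt{\log N})$ by Barbier, Ko and Rahman [6], and for rotationally invariant signals by Husson and Ko [7].
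* For $M/N\to\alpha\in(0,\infty)$ and Gaussian $P$, the Bayes estimator is an eigenvalue shrinker (see [8]), and $I(X;Y)/(NM)$ has a limit $g(\lambda)$ [5, Theorem 1].
* For $M/N\to\alpha$ and non-Gaussian $P$, the problem has been open. A mean-field formula going back to Sakata and Kabashima [9] neglects terms that matter in general [10]. Semerjian [11] conjectured that shrinkage is always optimal. Barbier, Camilli, Ko and Okajima [12] disproved this for discrete priors at large $\lambda$. From simulations they conjectured a first-order transition, with the Gaussian answer below it, and factor recovery and the mean-field formula above it.

To our knowledge, the mutual information at linear rank had not been rigorously determined for any non-Gaussian $P$ and any $\lambda>0$.

### The formula

We treat a more general model. Fix a finite set $\mathcal P$ of priors containing $G=\mathcal N(0,1)$, and a constant $\Lambda$. The rows $x_1,\dots,x_N\in\mathbb R^M$ of $X$ are independent, and $x_i$ has i.i.d. entries of law $P_i\in\mathcal P$. We observe
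$$Y_{ij}=\sqrt{\lambda_{ij}/N}\;x_i\cdot x_j+Z_{ij}\quad(i<j),\qquad S_i=\sqrt{h_i}\,x_i+Z_i', \tag{1.2}$$
with independent standard Gaussian noise and $\lambda_{ij}=\lambda_{ji},\,h_i\in[0,\Lambda]$.

This covers heteroscedastic noise, missing entries ($\lambda_{ij}=0$), and the rectangular model $Y=\sqrt{\lambda/N}\,UV^\top+Z$ (a bipartite profile). It also covers (1.1), whose diagonal carries only $O(M)$ information. Write $I_N(\lambda,h)=I(X;Y,S)$, and write $I_N^G$ when all priors are Gaussian.

For $v\in(0,1]^N$, consider Gaussian rows $x_i=\sqrt{1-v_i}\,x_i^0+\sqrt{v_i}\,g_i$, where $x_i^0$ and $g_i$ are independent standard Gaussian vectors and $X^0$ is revealed. Set
$$J_N(v,\lambda,h)=I(X;Y,S\mid X^0).$$
This does not depend on the priors. For scalars $x\sim P$ and $z\sim G$, set
$$\iota_P(\gamma)=I(x;\sqrt\gamma\,x+z),\qquad L_P(v)=\sup_{\gamma\ge0}\Big\{\iota_P(\gamma)-\tfrac12\log(1+v\gamma)\Big\}.$$

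**Theorem 1.** Let $M/N\to\alpha\in(0,\infty)$. Uniformly in $(P_i)$, $(\lambda_{ij})$ and $(h_i)$,
$$I_N(\lambda,h)=\inf_{v\in(0,1]^N}\Big\{J_N(v,\lambda,h)+M\sum_{i=1}^N L_{P_i}(v_i)\Big\}+o(N^2).$$
The infimum may be restricted to those $v$ that are invariant under all row permutations preserving the priors, $\lambda$ and $h$.

So (1.1) needs one scalar parameter, and the rectangular model needs two. For (1.1), the identity $I(X;Y\mid X^0)=I(X;Y)-I(X^0;Y)$ gives
$$\frac{I(X;Y)}{NM}=g(\lambda)-\Delta_N(\lambda)+o(1),\qquad \Delta_N(\lambda)=\sup_{0<v\le1}\Big\{\frac{I(X^0;Y)}{NM}-L_P(v)\Big\}, \tag{1.3}$$
where $I(X^0;Y)$ is computed in the Gaussian model. The function $\Delta_N$ is nonnegative and nondecreasing. Define
$$\lambda_c=\sup\{\lambda:\Delta_N(\lambda)\to0\}.$$

### Consequences

In (1.1), let $R_N(\lambda)$ be the minimum of $\mathbb E\|XX^\top-f(Y)\|_F^2/(N^2M)$ over all estimators $f$. Let $R_N^{\rm sh}(\lambda)$ be the minimum over orthogonally equivariant $f$. These are the shrinkers: they keep the eigenvectors of $Y$ and modify its eigenvalues. We measure factor recovery by the overlap under infinitesimal side information,
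$$q(\lambda)=\lim_{h\downarrow0}\limsup_{N\to\infty}\frac{\mathbb E\|\mathbb E[X\mid Y,S]\|_F^2}{NM}.$$

**Theorem 2.** Let $M/N\to\alpha\in(0,\infty)$ in (1.1).

(a) $\lambda_c>0$.

(b) If $0<\lambda<\lambda_c$, then $I(X;Y)/(NM)\to g(\lambda)$, $q(\lambda)=0$, and $R_N^{\rm sh}-R_N\to0$.

(c) If $\lambda>\lambda_c$, then $q(\lambda)\ge q_0(\alpha,P)>0$ and $\limsup_N(R_N^{\rm sh}-R_N)>0$.

(d) If $P$ has finite support, then $\lambda_c<\infty$. If $\mathrm{KL}(P\|G)$ is below a positive constant depending only on $\alpha$ and a bound for $\mathbb Ex^6$, then $\lambda_c=\infty$.

The statements about risks are made at points where the concave function $g$ is differentiable, hence outside a countable set.

In (b), the best shrinker approximates the posterior mean in mean square. It is therefore asymptotically Bayes optimal for all the weighted losses $\|\Omega(\cdot)\Pi^\top\|_F^2$ of [1] at once, provided the weights have bounded operator norm.

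**Theorem 3.** Let $M/N\to\alpha\in(0,\infty)$. There is $\lambda_0(\alpha,\mathcal P)>0$ such that $I_N(\lambda,0)=I_N^G(\lambda,0)+o(N^2)$ whenever $N^{-1}\sum_j\lambda_{ij}\le\lambda_0$ for all $i$. In the rectangular model with proportional dimensions, the risks of optimal singular value shrinkage and of the Bayes estimator satisfy $\int_0^{\lambda_0}(R_N^{\rm sh}-R_N)\,d\lambda\to0$.

Put $\Psi(u)=\frac1{4\alpha}\log(1+\lambda\alpha(2u-u^2))$ and $\mathrm{mmse}_P=2\iota_P'$. The mean-field prediction of [9, 12] for (1.1) is
$$\iota_P(r)-ru/2+\Psi(u),\qquad\text{where } u=\mathrm{mmse}_P(r),\quad r=2\Psi'(u). \tag{1.4}$$

**Theorem 4.** Let $P$ have finite support and $M/N\to\alpha\in(0,\infty)$. For all large $\lambda$, $\limsup_N I(X;Y)/(NM)$ is strictly smaller than the value (1.4) at every solution $(u,r)$.

**Theorem 5.** If $M\to\infty$ and $M=o(N)$ in (1.1), then
$$\frac{I(X;Y)}{NM}\to\min_{p\in[0,1]}\Big\{\iota_P(\lambda p)+\frac\lambda4(1-p)^2\Big\}.$$

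We do not evaluate the Gaussian quantity $J_N(v)/(NM)$ in closed form for $v<1$, and we do not prove that it converges. This is why Theorem 2(c) involves upper limits.

### Method

We replace the rows by Gaussian rows one at a time. Section 3 shows that, away from phase transitions, a posterior mean is close to a Lipschitz function of the underlying randomness. Section 4 computes the information in a linear channel whose signal-to-noise matrix has this property. Section 5 shows that a new row sees exactly such a channel.

The row-by-row scheme is a cavity argument. The resolvent form in Lemma 4.3 is the one predicted by adaptive TAP theory [13]. We also use Guerra's interpolation, its adaptive version [14], and the contact-point device of the Hamilton–Jacobi approach [15].

## 2. Preliminaries

From now on $|\cdot|$ is the Euclidean or Frobenius norm, $\|\cdot\|$ is the operator norm, and $K+s$ means $K+sI$. Constants $C,c>0$ may change from line to line. We write $\mathrm{mmse}(\theta\mid\mathcal D)=\mathbb E|\theta-\mathbb E[\theta\mid\mathcal D]|^2$, and $\theta^{[s]}=\sqrt s\,\theta+z$ with fresh standard Gaussian noise $z$.

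**(F1) Gaussian channels** [16, 17]. Let $x$ have finite moments and let $K\succeq0$. Put $\Phi(K)=I(x;K^{1/2}x+z)$. Let $\Sigma$ be the posterior covariance and $\bar\Sigma(K)=\mathbb E\Sigma$. Then $\Phi$ is concave, and
$$\nabla\Phi=\tfrac12\bar\Sigma,\qquad D\bar\Sigma[H]=-\mathbb E[\Sigma H\Sigma].$$
Independent observations with matrices $K_1$ and $K_2$ are equivalent to one observation with matrix $K_1+K_2$. We write $\Phi_P$ when $x$ has i.i.d. entries of law $P$.

**(F2) Continuity of entropy** (compare [18]). Suppose each of $U,V\in\mathbb R^d$ is distributed as a square-integrable vector plus independent standard Gaussian noise. If some coupling has $\mathbb E|U-V|^2\le w^2$, then their differential entropies differ by at most $\sqrt d\,w+w^2/2$.

Indeed, the entropy of $U$ is at most $-\mathbb E\log p_V(U)$. Expand around $V$, using $-\nabla^2\log p_V\preceq I$ and $\mathbb E|\nabla\log p_V(V)|^2\le d$, and then exchange the roles.

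**(F3) Operator norms.** For $M=O(N)$, the standard sub-Gaussian norm bound gives $\mathbb E(\|X\|/\sqrt N-C)_+^p\le C_pe^{-cN}$. By Jensen's inequality, such bounds pass to conditional expectations of $X/\sqrt N$ and $XX^\top/N$. We may therefore treat these operator norms as bounded, with exponentially small errors.

**(F4) The function $L_P$.** It is continuous and nonincreasing on $(0,1]$, and $0\le L_P(v)\le\frac12\log(1/v)$. Put $b(\gamma)=1/\mathrm{mmse}_P(\gamma)-\gamma$. By (F1) and Jensen's inequality, $b$ is nondecreasing, with $b(0)=1$. This is the single-crossing property of [19]. The derivative of $\iota_P(\gamma)-\frac12\log(1+v\gamma)$ has the sign of $1/v-b(\gamma)$. Hence, for every $\gamma\ge0$,
$$v=1/b(\gamma)\in[\mathrm{mmse}_P(\gamma),1]\quad\text{satisfies}\quad L_P(v)=\iota_P(\gamma)-\tfrac12\log(1+v\gamma). \tag{2.1}$$

**(F5) The function $J_N$.** Revealing $x_i^0$ is equivalent to a Gaussian observation of $x_i$ with signal-to-noise ratio $\hat h_i=1/v_i-1$. Thus
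$$J_N(v,\lambda,h)=I_N^G(\lambda,h+\hat h)+\frac M2\sum_i\log v_i. \tag{2.2}$$
Also, for $v\le v'$,
$$0\le J_N(v')-J_N(v)\le\frac M2\sum_i(v_i'-v_i)\Big(h_i+\frac1N\sum_j\lambda_{ij}\Big). \tag{2.3}$$
To see this, write $x_i=\sqrt{1-v_i'}\,x_i^0+\sqrt{v_i'-v_i}\,g_i'+\sqrt{v_i}\,g_i$. The difference is $I((g_i')_i;Y,S\mid X^0)$. By independence, it is at most the sum over $i$ of the information about $g_i'$ given all other signal variables. Each term is at most half the corresponding signal energy.

## 3. Posterior means are almost Lipschitz

All objects are sequences, and $n\to\infty$ is a scale. Let $\omega$ be a standard Gaussian vector of any finite dimension.

**Definition.** A random vector $f(\omega)$ with $\mathbb E|f|^2=O(n)$ is *almost Lipschitz at scale $n$* if, for every $\eta>0$, there are a constant $\ell$ and $\ell$-Lipschitz maps $f'$ with $\limsup\mathbb E|f-f'|^2/n\le\eta$.

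The property is preserved by uniformly Lipschitz maps that keep the second moment $O(n)$, and by perturbations of mean square $o(n)$. If $f$ takes values in a closed convex set, we may assume by projection that $f'$ does too.

A vector with $O(n)$ independent entries having laws in $\mathcal P$ is almost Lipschitz: write each entry as a function of one Gaussian variable, and approximate that function in $L^2$ by a Lipschitz one. The signal vector of (1.2),
$$\theta=\Big(\big(\sqrt{\lambda_{ij}/N}\,x_i\cdot x_j\big)_{i<j},\ \big(\sqrt{h_i}\,x_i\big)_i\Big), \tag{3.1}$$
is then almost Lipschitz at scale $NM$. This follows from (F3), because $\theta$ is a uniformly Lipschitz function of $X$ on the convex set $\|X\|\le C\sqrt N$.

**Lemma 3.1.** For any $\theta\in L^2$, any random variables $\mathcal D,U$, and any $\varepsilon>0$,
$$\mathbb E\big|\mathbb E[\theta|\mathcal D,U]-\mathbb E[\theta|\mathcal D]\big|^2\le\mathrm{mmse}(\theta|\mathcal D)-\mathrm{mmse}(\theta|\mathcal D,\theta^{[\varepsilon]})+\frac2\varepsilon I(\theta;U|\mathcal D).$$

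*Proof.* The left side equals $\mathrm{mmse}(\theta|\mathcal D)-\mathrm{mmse}(\theta|\mathcal D,U)$. By (F1) and the chain rule,
$$\begin{aligned}\tfrac\varepsilon2\mathrm{mmse}(\theta|\mathcal D,U)&\ge I(\theta;\theta^{[\varepsilon]}|\mathcal D,U)\ge I(\theta;\theta^{[\varepsilon]}|\mathcal D)-I(\theta;U|\mathcal D)\\&\ge\tfrac\varepsilon2\mathrm{mmse}(\theta|\mathcal D,\theta^{[\varepsilon]})-I(\theta;U|\mathcal D).\qquad\blacksquare\end{aligned}$$

**Definition.** The vector $\theta$ is *regular at scale $n$* if
$$r(\varepsilon):=\limsup n^{-1}\big[\mathrm{mmse}(\theta\mid\theta^{[1-\varepsilon]})-\mathrm{mmse}(\theta\mid\theta^{[1+\varepsilon]})\big]\to0\quad\text{as }\varepsilon\to0.$$

**Lemma 3.2.** Let $\theta=\theta(\omega_1)$ be almost Lipschitz and regular at scale $n$, and let $y=\theta+z$. Then $m=\mathbb E[\theta\mid y]$ is almost Lipschitz at scale $n$ as a function of $\omega=(\omega_1,z)$.

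*Proof. Step 1: continuity under arbitrary couplings.* Let $(\omega,\omega')$ be any coupling of two standard Gaussian vectors with $|\omega-\omega'|\le\delta\sqrt n$. Primes denote functions of $\omega'$, and we omit $o(n)$ terms, which are uniform over couplings. Since $\theta$ is almost Lipschitz,
$$\mathbb E|\theta-\theta'|^2+\mathbb E|y-y'|^2\le\rho n,\qquad \rho=\rho(\delta)\to0\text{ as }\delta\to0.$$
Let $U=y'+\sqrt{\varepsilon/(1-\varepsilon)}\,z''$ with fresh noise $z''$. This observation is equivalent to $\theta'^{[1-\varepsilon]}$. Hence $m''=\mathbb E[\theta'\mid U]$ satisfies $\mathbb E|m'-m''|^2\le r(\varepsilon)n$.

Given $y$, the vector $U-y$ is a Gaussian observation of $y'-y$. Thus $I(\theta;U\mid y)\le\rho n/(2\varepsilon)$. By Lemma 3.1, $\tilde m=\mathbb E[\theta\mid y,U]$ satisfies
$$\mathbb E|\tilde m-m|^2\le(r(\varepsilon)+\rho/\varepsilon^2)n.$$
Since $m''$ is a function of $U$,
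$$\mathbb E|\tilde m-m''|^2=\mathbb E|\theta-m''|^2-\mathbb E|\theta-\tilde m|^2\le(2r(\varepsilon)+\rho/\varepsilon^2+C\sqrt\rho)n.$$
Here we replaced $\theta$ by $\theta'$ in the first term, at cost $C\sqrt\rho\,n$, and compared both terms with $\mathrm{mmse}(\theta\mid y)$.

Fix $a>0$. Choosing first $\varepsilon$ and then $\delta$ small, we get $\mathbb E|m-m'|^2\le a^4n$ for all such couplings and all large $n$.

*Step 2: a large set without bad pairs.* Let $\mu$ be the law of $\omega$, and let
$$\mathcal B=\{(\omega,\omega'):|\omega-\omega'|\le\delta\sqrt n,\ |m(\omega)-m(\omega')|>a\sqrt n\}.$$
Take any coupling $\pi$ of $\mu$ with itself. Restrict it to $\mathcal B$, symmetrize, and put the missing marginal mass on the diagonal. Step 1 applies to the resulting coupling and gives $\pi(\mathcal B)\le a^2$.

Kellerer's duality theorem [20] states that, for Borel $\mathcal B$, the supremum of $\pi(\mathcal B)$ over couplings equals the infimum of $\mu(E_1)+\mu(E_2)$ over Borel sets such that every pair in $\mathcal B$ has $\omega\in E_1$ or $\omega'\in E_2$. So there is a set $\Omega_0$ with $\mu(\Omega_0)\ge1-2a^2$ and $(\Omega_0\times\Omega_0)\cap\mathcal B=\emptyset$.

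*Step 3: extension.* Gaussian concentration for the Lipschitz approximants of $\theta$ gives a constant $R$ with $\mathbb E(|\theta|-R\sqrt n)_+^2=o(n)$. By Jensen's inequality the same holds for $m$. We may therefore replace $m$ by its projection on the ball of radius $R\sqrt n$. Then, on $\Omega_0$,
$$|m(\omega)-m(\omega')|\le a\sqrt n+\ell|\omega-\omega'|,\qquad\ell=2R/\delta.$$
On a maximal $(a\sqrt n/\ell)$-separated subset of $\Omega_0$, the map $m$ is $2\ell$-Lipschitz. Extend it by Kirszbraun's theorem and project on the ball. The resulting $2\ell$-Lipschitz map is within $4a\sqrt n$ of $m$ on $\Omega_0$. Its mean square error is at most $(16+8R^2)a^2n$. ∎

## 4. Linear channels

Call a random $M\times M$ matrix $K$ *admissible* if $0\preceq K\preceq\kappa I$ for a constant $\kappa$, its law is invariant under conjugation by permutation matrices, and $\sqrt M\,K$ is almost Lipschitz at scale $M^2$.

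**Proposition 4.1.** Let $K$ be admissible, let $v_0=\mathrm{mmse}_P(\kappa+1)$, and put
$$d(v)=M^{-1}\,\mathbb E\big[\Phi_P(K)-\tfrac12\log\det(I+vK)\big].$$
Then $d(v)\le L_P(v)+o(1)$ uniformly in $v\in(0,1]$. Moreover, there is a deterministic $v=v_M\in[v_0,1]$ with $d(v)\ge L_P(v)-o(1)$.

We first consider deterministic $K\succeq0$ of bounded norm. Monotonicity and comparison with the linear estimator give $cI\preceq\bar\Sigma(K)\preceq(I+K)^{-1}$. So the matrix
$$B(K)=\bar\Sigma(K)^{-1}-K$$
satisfies $I\preceq B\preceq CI$. By (F1),
$$DB[H]=\mathbb E[VHV^\top],\qquad V=\bar\Sigma^{-1}(\Sigma-\bar\Sigma). \tag{4.1}$$
In particular, $B$ is monotone in the semidefinite order. For $\varepsilon\in(0,1)$, put $B_\varepsilon(K)=\varepsilon^{-1}\int_\varepsilon^{2\varepsilon}B(K+s)\,ds$.

**Lemma 4.2.** Fix $\varepsilon$ and $\kappa$. On $\{0\preceq K\preceq\kappa I\}$, the map $B_\varepsilon$ is $C/\varepsilon$-Lipschitz in Frobenius norm. The squared Hilbert–Schmidt norm of its derivative is $o(M^2)$, uniformly in $K$.

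*Proof.* Formula (4.1) holds for $DB_\varepsilon$ if $V$ is computed at $K+s$ and the expectation also averages $s$ over $[\varepsilon,2\varepsilon]$. With this convention,
$$\mathbb EVV^\top=\frac{B(K+2\varepsilon)-B(K+\varepsilon)}\varepsilon\preceq\frac C\varepsilon I,$$
$$\mathbb EV^\top V\preceq C\,\mathbb E\Sigma^2=C\,\frac{\bar\Sigma(K+\varepsilon)-\bar\Sigma(K+2\varepsilon)}\varepsilon\preceq\frac C\varepsilon I.$$
Cauchy–Schwarz gives $|\mathbb E\operatorname{Tr}(H'VHV^\top)|\le(C/\varepsilon)|H||H'|$. This is the Lipschitz bound.

Let $\Gamma$ be the second-moment matrix of $V$, regarded as a vector in $\mathbb R^{M^2}$, and let $V'$ be an independent copy of $V$. The squared Hilbert–Schmidt norm of $DB_\varepsilon$ is at most
$$|\mathbb E\,V\otimes V|^2=\mathbb E\langle V,V'\rangle^2=\operatorname{Tr}\Gamma^2\le(CM/\varepsilon)\,\|\Gamma\|.$$
Moreover $\|\Gamma\|\le CM\varepsilon^{-1}\int_\varepsilon^{2\varepsilon}\sigma_M(s)\,ds$, where
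$$\sigma_M(s)=M^{-1}\sup\{\operatorname{Var}\operatorname{Tr}(H\Sigma):H=H^\top,\ |H|\le1\}$$
is computed at $K+s$. It remains to show that this integral tends to zero along any sequence $K=K_M$.

For $H\succeq0$ we have $0\le\operatorname{Tr}(H\Sigma)\le\mathbb E[x^\top Hx\mid y]$. Splitting a symmetric $H$ into its positive and negative parts gives
$$\mathbb E(\operatorname{Tr}H\Sigma)^2\le C\|H\|_*^2, \tag{4.2}$$
where $\|\cdot\|_*$ is the nuclear norm. In particular, $\sigma_M\le C$.

By Helly's theorem, we may assume that the monotone functions $s\mapsto M^{-1}\operatorname{Tr}\bar\Sigma(K+s)$ converge. Fix a continuity point $s>0$ of the limit. The matrices $(1\pm a)(K+s)$ lie between $K+s-Ca$ and $K+s+Ca$. Therefore $\theta=(K+s)^{1/2}x$ is regular at scale $M$. By Lemma 3.2, the error $e=x-\mathbb E[x\mid y]$ is almost Lipschitz at scale $M$.

Approximate $e$ by a Lipschitz map $e'$ with values in a ball of radius $C\sqrt M$, as in Step 3 above. The Gaussian Poincaré inequality gives $\operatorname{Var}(e'^\top He')=O(M)$ for $\|H\|\le1$. So $e^\top He/M$ concentrates, uniformly in such $H$. It is also bounded in $L^4$, and hence $\operatorname{Var}(e^\top He)=o(M^2)$. Since $\operatorname{Tr}(H\Sigma)=\mathbb E[e^\top He\mid y]$,
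$$\sup_{\|H\|\le1}\operatorname{Var}\operatorname{Tr}(H\Sigma)=o(M^2). \tag{4.3}$$

For any $T>0$, a symmetric $H$ with $|H|\le1$ splits spectrally as $H_1+H_2$, with $\|H_1\|\le T/\sqrt M$ and $\|H_2\|_*\le\sqrt M/T$. Then (4.2) and (4.3) give $\limsup\sigma_M(s)\le C/T^2$. Thus $\sigma_M(s)\to0$ for almost every $s$, and dominated convergence finishes the proof. ∎

Now let $K$ be admissible, with mean spectral distribution $\nu$. For $t\in[0,1]$ and $s\ge0$, put
$$K_{t,s}=(1-t)K+s,\qquad u(t,s)=M^{-1}\mathbb E\operatorname{Tr}\bar\Sigma(K_{t,s}).$$
Define $\beta(t,s)\ge s+1$ by
$$\int\frac{\nu(dk)}{(1-t)k+\beta(t,s)}=u(t,s).$$
This function is continuous. It is locally Lipschitz and nondecreasing in $s$, and it is bounded uniformly in $M$ when $s$ is bounded.

**Lemma 4.3.** For fixed $\varepsilon\in(0,1)$, uniformly in $t\in[0,1]$ and $s\in[0,\kappa+1]$,
$$M^{-1}\mathbb E\big|\bar\Sigma(K_{t,s})-((1-t)K+\beta(t,s))^{-1}\big|^2\le C\,[u(t,s)-u(t,s+2\varepsilon)]+o(1),$$
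where $C$ does not depend on $\varepsilon$.

*Proof.* Choose an $\ell/\sqrt M$-Lipschitz map $K'(\omega)$ with $0\preceq K'\preceq\kappa I$ and $\mathbb E|K-K'|^2\le\eta M$. The Gaussian Poincaré inequality and Lemma 4.2 bound the total variance of $B_\varepsilon(K'_{t,s})$ by $(\ell^2/M)\,o(M^2)=o(M)$. Since $B_\varepsilon$ is Lipschitz and $\eta$ is arbitrary, the total variance of $B_\varepsilon(K_{t,s})$ is also $o(M)$.

Its mean is permutation invariant and has bounded operator norm. Hence the mean is within $O(1)$, in Frobenius norm, of $bI$ for a deterministic $b\in[1,C]$.

Next, $0\preceq B_\varepsilon(K_{t,s})-B(K_{t,s})\preceq B(K_{t,s+2\varepsilon})-B(K_{t,s})\preceq CI$. The expected trace of the last difference is at most $CM[u(t,s)-u(t,s+2\varepsilon)]$, because $\bar\Sigma\succeq cI$. So $M^{-1}\mathbb E|B(K_{t,s})-bI|^2$ obeys the claimed bound.

The resolvent identity now proves the lemma with $s+b$ in place of $\beta(t,s)$. Taking normalized traces shows that $|s+b-\beta(t,s)|^2$ obeys the same bound. ∎

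*Proof of Proposition 4.1.* Let $a(t,\beta)\in[0,\kappa]$ be the mean of $k$ under the probability measure proportional to $((1-t)k+\beta)^{-2}\nu(dk)$. Increasing $\beta$ reweights this measure by a nondecreasing function of $k$. So $a$ is nondecreasing in $\beta$. Put
$$\phi(t,\beta,a)=\frac12\int\frac{a-k}{(1-t)k+\beta}\,\nu(dk).$$
The derivative $\partial_\beta\phi$ has the sign of $a(t,\beta)-a$. Consequently,
$$\beta\mapsto\phi(t,\beta,a(t,\beta_*))\quad\text{is minimized at }\beta=\beta_*. \tag{4.4}$$

Fix $\delta\in(0,1)$. Let $s(0)$ be uniform on $(0,\delta)$ and solve
$$\dot s=a(t,\beta_*(t,s)),$$
where $\beta_*(t,s)$ is either $s+1/v$ or $\beta(t,s)$. In both cases the right side is nondecreasing in $s$, so distances between solutions do not decrease. Hence $s(t)\in[0,\kappa+1]$ has density at most $1/\delta$. It follows that the average of $u(t,s(t))-u(t,s(t)+2\varepsilon)$ is at most $2\varepsilon/\delta$.

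Let $d_t(v)$ be $d(v)$ with $K$ replaced by $K_{t,s(t)}$. By (F1),
$$\partial_td_t(v)=\phi(t,\beta(t,s),\dot s)-\phi(t,s+1/v,\dot s)+\mathrm{err}(t),$$
where the error comes only from the $\Phi_P$ term. Apply Lemma 4.3 with $\varepsilon=\delta^2$. For some initial value $s(0)$,
$$\int_0^1|\mathrm{err}(t)|\,dt\le C\sqrt\delta+o(1).$$
At the endpoints, $d_0(v)=d(v)+O(\delta)$ and $d_1(v)=\iota_P(\gamma)-\frac12\log(1+v\gamma)$, where $\gamma=s(1)$.

If $\beta_*=s+1/v$, then (4.4) gives $d_0(v)\le d_1(v)+C\sqrt\delta+o(1)$. Also $d_1(v)\le L_P(v)$.

If $\beta_*=\beta(t,s)$, the path does not depend on $v$. Now (4.4) gives $d_0(v)\ge d_1(v)-C\sqrt\delta-o(1)$ for every $v$. By (2.1), some $v\in[v_0,1]$ has $d_1(v)=L_P(v)$.

Let $\delta\to0$. ∎

## 5. Adding one row

Single out one row $x$ in (1.2), with prior $P$ and side parameter $h$. Call the other rows the *bulk*. In this section $X$ denotes the bulk, and $\mathcal D$ denotes the observations that involve only the bulk. The remaining observations are
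$$y=Wx+z,\qquad y'=\sqrt h\,x+z'.$$
If $x$ is row $i$, then $W$ has rows $\sqrt{\lambda_{ij}/N}\,x_j^\top$, $j\ne i$. Define
$$\hat W=\mathbb E[W\mid\mathcal D],\quad R=W-\hat W,\quad A=\mathbb E[RR^\top\mid\mathcal D],\quad K=\hat W^\top(I+A)^{-1}\hat W.$$

**Proposition 5.1.** Let $M/N\to\alpha\in(0,\infty)$. Suppose that all signal-to-noise parameters are bounded, that those of the bulk are bounded away from zero, and that the bulk signal vector (3.1) is regular at scale $N^2$. Then $K$ equals an admissible matrix outside an event of exponentially small probability, and
$$I(X,x;y,y'\mid\mathcal D)=\tfrac12\mathbb E\log\det(I+A)+\mathbb E\Phi_P(K+h)+o(N). \tag{5.1}$$
The constant $\kappa$ depends only on $\alpha$, $\mathcal P$ and an upper bound for the $\lambda_{ij}$.

*Proof. Step 1: admissibility.* The matrix $W$ and the off-diagonal part of $WW^\top$ are images of the bulk signal $\theta$ under linear maps of norm $O(N^{-1/2})$. The diagonal of $WW^\top$ has total variance $O(1)$. Put $Q=\mathbb E[WW^\top\mid\mathcal D]$. By Lemma 3.2, $\sqrt N(\hat W,Q)$ is almost Lipschitz at scale $N^2$.

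The matrix $K=\hat W^\top(I+Q-\hat W\hat W^\top)^{-1}\hat W$ is a Lipschitz function of $(\hat W,Q)$ on the convex set $\{\hat W\hat W^\top\preceq Q\preceq\kappa I\}$, and $K\preceq\kappa I$ there. Project $(\hat W,Q)$ on this set and use (F3). Permutation invariance follows from the exchangeability of the columns of $X$.

*Step 2: weak side information.* Put $w=Rx$ and $\mathcal F=\sigma(\mathcal D,x,w+z)$. Steps 2 to 4 prove
$$\mathbb E\big|\mathbb E[w-Az\mid\mathcal F]\big|^2=o(N). \tag{5.2}$$

Fix $\varepsilon_0>0$. For $\varepsilon\in[\varepsilon_0,2\varepsilon_0]$, let $W^+=W+\Xi/\sqrt{\varepsilon N}$, where $\Xi$ is a fresh standard Gaussian matrix. Let $D=\mathbb E[W\mid\mathcal D,W^+]-\hat W$. Define $A^+$ as we defined $A$, but conditioning throughout on $(\mathcal D,W^+)$.

The observation $W^+$ carries information $O(\varepsilon_0N^2)$. Apply Lemma 3.1 to $\theta$, and use regularity, the linear maps of Step 1, and (F3). For large $N$ this gives
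$$\mathbb E|D|^2+\mathbb E|A^+-A|^2\le\eta N,\qquad\eta=\eta(\varepsilon_0)\to0\text{ as }\varepsilon_0\to0. \tag{5.3}$$

The quantity $\mathrm{mmse}(W\mid\mathcal D,W^+)$ is $O(N)$ and is monotone in $\varepsilon$. By the pigeonhole principle, we can choose $\varepsilon=\varepsilon_N$ so that it drops by only $O(\sqrt N)$ when the signal-to-noise ratio $\varepsilon N$ increases by $\sqrt N$. Lemma 3.1, with parameter $\sqrt N$, then shows that for any $U$,
$$I(W;U\mid\mathcal D,W^+)=O(N)\quad\Longrightarrow\quad\mathbb E\big|\mathbb E[R\mid\mathcal D,W^+,U]-D\big|^2=O(\sqrt N). \tag{5.4}$$

*Step 3: one block of coordinates.* Split the $M$ coordinates into $k$ nearly equal blocks, where $k$ is a large constant. Write $x=\sum_{j=1}^k\xi_j$, with $\xi_j$ supported on block $j$. Put
$$n_j=\Xi\xi_j/\sqrt{\varepsilon N},\qquad\rho_j^2=|\xi_j|^2/(\varepsilon N),\qquad\rho^2=2M/(k\varepsilon N).$$
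Take $k$ so large that $\rho^2\le1/2$. We work on the $x$-measurable event that all $\rho_j\le\rho$. Its complement has probability $o(1)$ and, by fourth-moment bounds, contributes $o(N)$ to (5.2).

Fix $j$. Given $x$, realize the noise as
$$z=n_j+\zeta+\zeta',\qquad\zeta\sim\mathcal N(0,\tfrac12I),\quad\zeta'\sim\mathcal N(0,(\tfrac12-\rho_j^2)I),$$
with fresh $\zeta,\zeta'$. This does not change the law of $(\mathcal D,X,x,z)$. Let $U=(x-\xi_j,\ R(x-\xi_j)+\zeta)$, which satisfies the hypothesis of (5.4). We have
$$w+z=(W^+-\hat W)\xi_j+\big(R(x-\xi_j)+\zeta\big)+\zeta'.$$
So $\mathcal F$ is contained in the $\sigma$-field of $(\mathcal D,W^+,U,\xi_j,\zeta')$. Given $(\mathcal D,W^+,U)$, the pair $(\xi_j,\zeta')$ is independent of $W$. The tower property and (5.4) therefore give
$$\mathbb E[R\xi_j\mid\mathcal F]=\mathbb E[D\xi_j\mid\mathcal F]+o_{L^2}(\sqrt N). \tag{5.5}$$

Now condition on $\mathcal G=\sigma(\mathcal D,X,x)$. Then $D\xi_j$ is a function of $\Xi$, and $z$ depends on $\Xi$ only through $n_j$. The standard Gaussian vectors $z$ and $n_j/\rho_j$ have correlation $\rho_j$. So conditioning on $z$ multiplies the degree-$p$ Hermite component in $n_j/\rho_j$ by $\rho_j^p$. Hence
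$$\mathbb E[D\xi_j\mid\mathcal G,z]=\mathbb E[D\mid\mathcal G]\xi_j+T_jz+e_j,\qquad T_j=\mathbb E[D\xi_jn_j^\top\mid\mathcal G], \tag{5.6}$$
where $\mathbb E[|e_j|^2\mid\mathcal G]\le\rho^4\,\mathbb E[|D\xi_j|^2\mid\mathcal G]$. The case $\rho_j=0$ is trivial.

*Step 4: summing the blocks.* The right side of (5.6) is a function of $(\mathcal D,X,x,z)$, whose law does not depend on the realization chosen for block $j$. Since $\mathcal F\subset\sigma(\mathcal G,z)$, we may insert (5.6) in (5.5) and sum over $j$. With $T=\sum_jT_j$,
$$\mathbb E[w\mid\mathcal F]=\mathbb E\Big[\mathbb E[D\mid\mathcal G]x+Tz+\sum_je_j\Bigm|\mathcal F\Big]+o_{L^2}(\sqrt N).$$
We have $\sum_j\mathbb E|D\xi_j|^2=\mathbb E|Dx|^2=\mathbb E|D|^2\le\eta N$. So the first term has mean square at most $\eta N$, and $\sum_je_j$ has mean square at most $k\rho^4\eta N$.

The matrices $T_j$ are defined for every $x$, and they are independent given $(\mathcal D,X)$. By Bessel's inequality,
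$$\sum_j\mathbb E|T_j|^2\le\sum_j\mathbb E\big[\rho_j^2|D\xi_j|^2\big]\le C\rho^2\eta N.$$
The derivative of $D$ with respect to $W^+$ is $\varepsilon N$ times the posterior covariance of $W$. Gaussian integration by parts thus gives
$$\mathbb E[T\mid\mathcal D,X]=(\varepsilon N)^{-1/2}\,\mathbb E[D\,\Xi^\top\mid\mathcal D,X]=\mathbb E[A^+\mid\mathcal D,X].$$
By (5.3), $\mathbb E|(T-A)z|^2=\mathbb E|T-A|^2\le C\eta N$.

Since $k\rho^4\le1$ for large $k$, the left side of (5.2) is at most $C\eta N+o(N)$. Letting $\varepsilon_0\to0$ proves (5.2).

*Step 5: the residual is Gaussian noise.* By (5.2), $\mathbb E[w\mid\mathcal F]$ equals $A(I+A)^{-1}(w+z)$ up to mean square $o(N)$. Since $\mathbb E[ww^\top\mid\mathcal D]=A$,
$$\mathrm{mmse}(w\mid\mathcal F)=\mathbb E\operatorname{Tr}A(I+A)^{-1}+o(N).$$
Apply this with $\sqrt t\,W$ in place of $W$, and integrate over $t\in(0,1]$. By (F1) and dominated convergence,
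$$I(X;w+z\mid\mathcal D,x)=\tfrac12\mathbb E\log\det(I+A)+o(N).$$
Equivalently,
$$\mathbb E\,\mathrm{KL}\big(\mathrm{law}(w+z\mid\mathcal D,x)\,\big\|\,\mathcal N(0,I+A)\big)=o(N).$$

For this Gaussian law, Talagrand's transport inequality reads $W_2^2\le2\|I+A\|\,\mathrm{KL}$. Together with (F3), it provides a vector $\tilde z$ whose law given $(\mathcal D,x)$ is $\mathcal N(0,I+A)$, with $\mathbb E|w+z-\tilde z|^2=o(N)$.

By (F2), the entropies of $(y,y')$ and $(\hat Wx+\tilde z,y')$ given $\mathcal D$ differ by $o(N)$. The second entropy exceeds that of $(z,z')$ by exactly $\frac12\mathbb E\log\det(I+A)+\mathbb E\Phi_P(K+h)$. This proves (5.1). ∎

## 6. Proof of Theorem 1

Fix a small $\varepsilon>0$. Raise every $\lambda_{ij}$ and $h_i$ to at least $\varepsilon$, and restrict $v$ to $[\varepsilon,1]^N$. By (F1) and (2.3), this changes both sides by $O(\varepsilon N^2)$. It suffices to prove the theorem with these restrictions.

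**Enforcing regularity.** A *configuration* $\mathbf c$ assigns to each row a prior in $\mathcal P$ and a side parameter in $[\varepsilon,\Lambda+1/\varepsilon]$. Let $F(\mathbf c,s)$ be the mutual information when all signal-to-noise parameters are multiplied by $s$. It is concave in $s$, with derivative $O(N^2)$. For small $\delta>0$, put
$$\tilde F(\mathbf c)=\min_{s\in[1/2,2]}\big\{F(\mathbf c,s)+N^2(s-1)^2/\delta\big\}.$$
A minimizer $s_*$ satisfies $|s_*-1|=O(\delta)$, and $\tilde F(\mathbf c)=F(\mathbf c,1)+O(\delta N^2)$. These constants may depend on $\varepsilon$. By minimality, for small $a$,
$$2F(\mathbf c,s_*)-F(\mathbf c,s_*+2a)-F(\mathbf c,s_*-2a)\le8a^2N^2/\delta.$$

Deleting any one row changes $F$ by $O(N)$. The information $F_0(s)$ of the remaining bulk is concave, so
$$F_0'(s_*-a)-F_0'(s_*+a)\le8aN^2/\delta+O(N/a).$$
By (F1), the bulk at $s_*$ is regular. This holds along every sequence of configurations and deleted rows. The errors in Propositions 4.1 and 5.1 are therefore uniform over these choices.

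**Changing one row.** Suppose $\mathbf c'$ is obtained from $\mathbf c$ by changing the data of one row from $(P,h)$ to $(P',h')$. Use $s_*$ as a competitor in $\tilde F(\mathbf c')$, and apply (5.1) twice with the same bulk. The determinant terms cancel, and
$$\tilde F(\mathbf c')-\tilde F(\mathbf c)\le\mathbb E\Phi_{P'}(K+h')-\mathbb E\Phi_P(K+h)+O(\delta N)+o(N). \tag{6.1}$$
Recall that $\hat h_i=1/v_i-1$, so
$$\Phi_G(K+h_i+\hat h_i)=\tfrac12\log\det(I+v_i(K+h_i))-\tfrac M2\log v_i.$$

**Upper bound.** Fix $v\in[\varepsilon,1]^N$. Start from the configuration $(G,h_i+\hat h_i)_i$ and change the rows one by one to $(P_i,h_i)$. Apply (6.1) and the first part of Proposition 4.1 to $K+h_i$. Step $i$ increases $\tilde F$ by at most
$$ML_{P_i}(v_i)+\tfrac M2\log v_i+O(\delta N)+o(N).$$
Summing and using (2.2), we get $I_N\le J_N(v)+M\sum_iL_{P_i}(v_i)+O(\delta N^2)+o(N^2)$.

**Lower bound.** Start from $(P_i,h_i)_i$. At step $i$, let $v_i$ be given by the second part of Proposition 4.1 for the current matrix $K+h_i$, and change row $i$ to $(G,h_i+\hat h_i)$. The lower bound $v_0$ on $v_i$ depends only on $\alpha$, $\Lambda$ and $\mathcal P$. So $v_i\ge\varepsilon$ if $\varepsilon$ is small. Step $i$ increases $\tilde F$ by at most
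$$-ML_{P_i}(v_i)-\tfrac M2\log v_i+O(\delta N)+o(N).$$
Summing gives $J_N(v)+M\sum_iL_{P_i}(v_i)\le I_N+O(\delta N^2)+o(N^2)$ for this $v$.

Let $N\to\infty$, then $\delta\to0$, then $\varepsilon\to0$. This proves the formula.

**Symmetry.** By (F1), the mixed derivatives of $I_N^G$ in the side parameters are nonpositive. By (2.2), the objective is then continuous and submodular on $[\varepsilon,1]^N$. Its set of minimizers is therefore closed under coordinatewise maxima. The maximum over the orbit of one minimizer is an invariant minimizer. ∎

## 7. Proofs of Theorems 2 and 3

### Two estimates

First, for every profile $\lambda$ and all $h_i\ge0$,
$$I_N^G(\lambda,h)\ge I_N^G(\lambda,0)+M\sum_i\big(h_i/2-C_1h_i^2\big),\qquad C_1=C_1(\alpha). \tag{7.1}$$
Indeed, $I(X;S\mid Y)\ge I(X;S\mid XX^\top)$. Given $XX^\top$, the Gaussian matrix $X$ is distributed as $XO$, with $O$ Haar orthogonal. Using $\mathrm{KL}\le\log(1+\chi^2)$,
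$$\begin{aligned}I(X;S\mid XX^\top)&=\frac M2\sum_ih_i-\mathbb E\,\mathrm{KL}\big(\mathrm{law}(S\mid XX^\top)\,\|\,\mathcal N(0,I)\big)\\&\ge\frac M2\sum_ih_i-\mathbb E\log\mathbb E_O\,e^{\operatorname{Tr}(HO)},\qquad H=X^\top\operatorname{diag}(h)X.\end{aligned}$$
Realize $O$ as the polar factor of a standard Gaussian matrix $\Xi$. Then $\mathbb E[\Xi\mid O]=c_MO$ with $c_M\ge c\sqrt M$. Jensen's inequality gives $\log\mathbb E_Oe^{\operatorname{Tr}(HO)}\le C|H|^2/M$. Finally, $\mathbb E|H|^2\le M(N+M+1)\sum_ih_i^2$. This proves (7.1).

Second, $\mathrm{mmse}_P''=\mathbb E[2\mu_2^3-\mu_3^2]$, where $\mu_k$ is the $k$th central posterior moment [19]. This is bounded by $C\,\mathbb Ex^6$. Hence $\iota_P(\gamma)\ge\frac12\log(1+\gamma)-C\gamma^3$, and
$$L_P(v)\ge\sup_{0\le\gamma\le1}\{(1-v)\gamma/4-C\gamma^3\}\ge c(1-v)^{3/2}.$$
We can therefore fix $v_*<1$, depending only on $\alpha$ and a sixth-moment bound, such that $L_P(v)\ge2C_1(1/v-1)^2$ on $[v_*,1]$ and $h_*:=1/v_*-1\le1/(4C_1)$.

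Combine this with (2.2), (7.1) and $\log v_i\ge-\hat h_i$. For $v\in[v_*,1]^N$ we obtain
$$J_N(v,\lambda,h)+M\sum_iL_{P_i}(v_i)\ge I_N^G(\lambda,0)+M\sum_i\big(h_i/2-2C_1h_i^2\big). \tag{7.2}$$

### The risk of shrinkage

In (1.1), replace $XX^\top$ by $OXX^\top O^\top$, with $O$ an independent Haar matrix. The posterior mean in this rotated model is equivariant. Every equivariant estimator has the same risk in the two models. So $R_N^{\rm sh}$ is the Bayes risk of the rotated model.

Couple the rotated signal with the Gaussian one by using the same eigenvectors and ordered eigenvalues. By the Marchenko–Pastur theorem and (F3), the two signals, divided by $\sqrt N$, are at mean square distance $o(N^2)$. Then (F1) and (F2) give
$$\frac14\int_0^\lambda R_N^{\rm sh}=\frac{I_N^G(\lambda,0)}{NM}+o(1),\qquad\frac14\int_0^\lambda R_N=\frac{I_N(\lambda,0)}{NM}+o(1). \tag{7.3}$$
The same argument with two-sided rotations proves (7.3) for the rectangular model, because the limiting singular value law of $UV^\top/N$ does not depend on the priors [21, Chapter 4].

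### Proof of Theorem 3

Take $\lambda_0=2\min_{P\in\mathcal P}L_P(v_*)>0$. By (2.3), raising a coordinate $v_i<v_*$ to $1$ does not increase the objective in Theorem 1. So (7.2) shows that the infimum is at least $I_N^G(\lambda,0)$. This value is attained at $v=(1,\dots,1)$. The statement about risks follows from (7.3). ∎

### Proof of Theorem 2

Part (a) follows from Theorem 3.

For the other parts, consider $\vartheta=(x_i\cdot x_j/\sqrt N)_{i<j}$ in the Gaussian model (1.2) with constant $\lambda$ and $h=0$. Given the other rows, $x_i$ has posterior covariance $(I+\lambda N^{-1}\sum_{j\ne i}x_jx_j^\top)^{-1}$. With (F3), this gives
$$\mathrm{mmse}(\vartheta\mid Y)\ge cN^2/(1+\lambda). \tag{7.4}$$
Form $\vartheta^0$ from $X^0$ in the same way. Then $\mathbb E[\vartheta^0\mid X,Y]=(1-v)\vartheta$. Test the vector $\mathbb E[\vartheta|Y,X^0]-\mathbb E[\vartheta|Y]$ against $\vartheta^0$ and use Cauchy–Schwarz. For $v\le v_*$,
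$$2\,\partial_\lambda I(X^0;Y)=\mathbb E\big|\mathbb E[\vartheta|Y,X^0]-\mathbb E[\vartheta|Y]\big|^2\ge\frac{(1-v)^2\,\mathrm{mmse}(\vartheta|Y)^2}{\mathbb E|\vartheta^0|^2}\ge\frac{cN^2}{(1+\lambda)^2}. \tag{7.5}$$
Also, (7.3) and concavity give $R_N^{\rm sh}(\lambda)\to4g'(\lambda)$ wherever $g'(\lambda)$ exists.

*(b)* By (1.3), the normalized information converges to $g$ on $[0,\lambda_c)$. Concavity gives $R_N\to4g'$ at points of differentiability.

Choose $\lambda'\in(\lambda,\lambda_c)$. Since $\Delta_N(\lambda')\to0$, (7.5) shows that for all $v\le v_*$,
$$\frac{J_N(v,\lambda,0)}{NM}+L_P(v)\ge g(\lambda)+c-o(1),$$
where $c>0$ depends on $\lambda$ and $\lambda'$. For $v\ge v_*$ we use (7.2). Since $J_N$ increases with $h$, Theorem 1 gives, for all small $h$,
$$g(\lambda)+\frac h2-2C_1h^2-o(1)\le\frac{I_N(\lambda,h)}{NM}\le g(\lambda)+\frac h2+o(1).$$
Compare the values at $h$ and $2h$. By concavity, $\mathrm{mmse}(X\mid Y,S)/(NM)\ge1-Ch-o(1)$. Hence $q(\lambda)=0$.

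*(c)* Choose $\lambda'\in(\lambda_c,\lambda)$ and a subsequence along which $\Delta_N(\lambda')$ is bounded away from zero. By (7.2), on $[\lambda',\lambda]$ the supremum defining $\Delta_N$ may be restricted to $v\le v_*$. So (7.5) gives
$$\Delta_N(\lambda)-\Delta_N(\lambda-a)\ge ca\qquad(0<a\le\lambda-\lambda').$$
By concavity and (1.3),
$$\tfrac14R_N(\lambda)\le\frac{g(\lambda)-g(\lambda-a)}a-c+o(1).$$
Letting $a\to0$ proves the gap in risk.

Next, take a near-minimizer $v\le v_*$ for $h=0$, and use it in Theorem 1 at $h>0$. This gives $I_N(\lambda,h)\le I_N(\lambda,0)+NMv_*h/2+o(N^2)$. By concavity, $\mathrm{mmse}(X\mid Y,S)/(NM)\le v_*+o(1)$ along the subsequence. Hence $q(\lambda)\ge1-v_*$.

*(d)* If $P$ has finite support, then $I(X;Y)/(NM)$ is at most the Shannon entropy $H(P)$, whereas $g(\lambda)\to\infty$ by (7.4). So $\lambda_c<\infty$, as in [12].

Now suppose $\mathrm{KL}(P\|G)\le h_*/4$. By data processing, $\iota_P(\gamma)\ge\frac12\log(1+\gamma)-h_*/4$. So $L_P(v)\ge\frac12\log(1/v)-h_*/4$. For $v\le v_*$, (2.2) and (7.1) give
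$$J_N(v,\lambda,0)+NML_P(v)\ge I_N^G(\lambda,h_*)-NMh_*/4\ge I_N^G(\lambda,0).$$
Together with (7.2), this shows that $\Delta_N(\lambda)\to0$ for every $\lambda$. ∎

## 8. Proof of Theorem 4

Let $(u,r)$ solve (1.4). Concavity gives $\iota_P(r)\ge ru/2$. So there is nothing to prove if $\Psi(u)>H(P)$. Otherwise $\lambda u\le C$, and then $r\ge c\lambda$ for large $\lambda$. Since $P$ has finite support, $0<u\le Ce^{-c\lambda}$.

Put $v=u/(1-ru)$ and $d=vr$. Then $d>0$, and $d\to0$ as $\lambda\to\infty$. By (2.1), $L_P(v)=\iota_P(r)-\frac12\log(1+d)$.

We bound $J_N$ in the model (1.1). Condition on $X^0$ and rotate to the eigenbasis of $X^0X^{0\top}/N$, with eigenvalues $a_i$. The off-diagonal entries of $XX^\top/\sqrt N$ then have variances $v(1-v)(a_i+a_j)+v^2M/N$. The Gaussian maximum entropy bound and the Marchenko–Pastur theorem give
$$\limsup_N\frac{J_N(v,\lambda,0)}{NM}\le\Psi(v)+\frac1{4\alpha}\mathbb E\log(1+\tau\xi),\qquad\tau=2v\Psi'(v).$$
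Here $\xi$ is the sum of two independent centered free Poisson variables of rate $\alpha$. It is bounded, with
$$\mathbb E\xi^2=\mathbb E\xi^3=2\alpha,\qquad\mathbb E\xi^4=2\alpha+10\alpha^2.$$
By Theorem 1, $\limsup_N I(X;Y)/(NM)$ minus the value (1.4) is at most
$$\Big[\Psi(v)-\Psi(u)-\frac r2(v-u)\Big]+\frac{d-\log(1+d)}2+\frac1{4\alpha}\mathbb E\log(1+\tau\xi). \tag{8.1}$$

Put $\sigma=2\alpha+1/\lambda$. On $[u,v]$ we have $2\Psi''=-\sigma r^2(1+O(d))$, and $v-u=vd/(1+d)$. Therefore $\tau=d-\sigma d^3+O(d^4)$. Up to $O(d^5)$, uniformly in large $\lambda$, the three terms of (8.1) are
$$-\frac\sigma4d^4,\qquad\frac{d^2}4-\frac{d^3}6+\frac{d^4}8,\qquad-\frac{d^2}4+\frac{d^3}6+\Big(\frac\sigma2-\frac{1+5\alpha}8\Big)d^4.$$
Their sum is $\big(\frac1{4\lambda}-\frac\alpha8\big)d^4+O(d^5)$, which is negative for large $\lambda$. ∎

## 9. Proof of Theorem 5

Use (1.2) with constant parameters. Put
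$$f_N(\lambda,h)=\frac{I_N(\lambda,h)}{NM},\qquad m=\mathbb E[X\mid Y,S],\qquad q_N=\frac{\mathbb E|m|^2}{NM}.$$
By (F1), $f_N$ is concave and uniformly Lipschitz, and
$$\partial_hf_N=\frac{1-q_N}2,\qquad\partial_\lambda f_N=\frac14\Big(1-\frac{\mathbb E|\mathbb E[XX^\top\mid Y,S]|^2}{N^2M}\Big)+O(M/N).$$
It suffices to work along a subsequence on which $f_N$ converges. We claim that
$$\partial_\lambda f_N-(1-q_N^2)/4\to0\quad\text{in }L^1\text{ on bounded subsets of }(0,\infty)^2. \tag{9.1}$$

Let $\Sigma$ be the posterior covariance of $X$, regarded as a vector. By Cauchy–Schwarz,
$$|\mathbb E[XX^\top\mid Y,S]-mm^\top|^2\le M\operatorname{Tr}\Sigma^2.$$
By (F1), $\int_0^\infty\mathbb E\operatorname{Tr}\Sigma^2\,dh\le NM$. Since $M=o(N)$, we may replace $\mathbb E[XX^\top\mid Y,S]$ by $mm^\top$ in proving (9.1).

The limit of $f_N$ is differentiable at almost every $(\lambda,h)$. At such a point, the signal (3.1) is regular at scale $NM$. By Lemma 3.2, $m$ is almost Lipschitz. By (F3), we may choose its Lipschitz approximants $m'$ with $\|m'\|\le C\sqrt N$.

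The matrix $m'^\top m'/N$ has $M^2$ entries, and each is $O(N^{-1/2})$-Lipschitz. Its total variance is thus $O(M^2/N)=o(M)$. By approximation, the total variance of $m^\top m/N$ is also $o(M)$. By exchangeability of the columns, its mean is within $O(1)$ of $q_NI$. Hence
$$\frac{\mathbb E|mm^\top|^2}{N^2M}=\frac{\mathbb E|m^\top m|^2}{N^2M}=q_N^2+o(1).$$
Dominated convergence proves (9.1).

Now follow the path $((1-t)\lambda,h(t))$, with $\dot h=\lambda p$ and $h(0)$ uniform on $(0,\delta)$. Take $p$ either constant or equal to $q_N((1-t)\lambda,h)$. Since $q_N$ is nondecreasing in $h$, the density of $h(t)$ is at most $1/\delta$, as in Section 4. By (9.1), for some initial value,
$$f_N(\lambda,0)=\iota_P\Big(\lambda\int_0^1p\,dt\Big)+\frac\lambda4\int_0^1\big[(1-p)^2-(q_N-p)^2\big]\,dt+O(\delta)+o(1).$$
Constant $p$ gives the upper bound in Theorem 5. The choice $p=q_N$ and Jensen's inequality give the lower bound. Let $\delta\to0$. ∎

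## References

1. W. Leeb, Matrix denoising for weighted loss functions and heterogeneous signals, arXiv:1902.09474.
2. M. Gavish, D. Donoho, Optimal shrinkage of singular values, *IEEE Trans. Inf. Theory* 63 (2017).
3. J. Barbier, M. Dia, N. Macris, F. Krzakala, T. Lesieur, L. Zdeborová, Mutual information for symmetric rank-one matrix estimation: a proof of the replica formula, arXiv:1606.04142.
4. M. Lelarge, L. Miolane, Fundamental limits of symmetric low-rank matrix estimation, *Probab. Theory Relat. Fields* 173 (2019).
5. F. Pourkamali, J. Barbier, N. Macris, Matrix inference in growing rank regimes, *IEEE Trans. Inf. Theory* 70 (2024); arXiv:2306.01412.
6. J. Barbier, J. Ko, A. Rahman, A multiscale cavity method for sublinear-rank symmetric matrix factorization, arXiv:2403.07189.
7. J. Husson, J. Ko, Spherical integrals of sublinear rank, arXiv preprint (2022).
8. J. Bun, R. Allez, J.-P. Bouchaud, M. Potters, Rotational invariant estimator for general noisy matrices, *IEEE Trans. Inf. Theory* 62 (2016).
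9. A. Sakata, Y. Kabashima, Statistical mechanics of dictionary learning, *EPL* 103 (2013).
10. A. Maillard, F. Krzakala, M. Mézard, L. Zdeborová, Perturbative construction of mean-field equations in extensive-rank matrix factorization and denoising, arXiv:2110.08775.
11. G. Semerjian, Matrix denoising: Bayes-optimal estimators via low-degree polynomials, *J. Stat. Phys.* 191 (2024).
12. J. Barbier, F. Camilli, J. Ko, K. Okajima, On the phase diagram of extensive-rank symmetric matrix denoising beyond rotational invariance, arXiv:2411.01974.
13. M. Opper, O. Winther, Adaptive and self-averaging Thouless–Anderson–Palmer mean-field theory for probabilistic modeling, *Phys. Rev. E* 64 (2001).
14. J. Barbier, N. Macris, The adaptive interpolation method: a simple scheme to prove replica formulas in Bayesian inference, *Probab. Theory Relat. Fields* 174 (2019).
15. T. Dominguez, J.-C. Mourrat, *Statistical Mechanics of Mean-Field Disordered Systems: A Hamilton–Jacobi Approach*, EMS Press, 2024.
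16. D. Guo, S. Shamai, S. Verdú, Mutual information and minimum mean-square error in Gaussian channels, *IEEE Trans. Inf. Theory* 51 (2005).
17. G. Reeves, H. Pfister, A. Dytso, Mutual information as a function of matrix SNR for linear Gaussian channels, *Proc. IEEE ISIT* (2018).
18. Y. Polyanskiy, Y. Wu, Wasserstein continuity of entropy and outer bounds for interference channels, *IEEE Trans. Inf. Theory* 62 (2016).
19. D. Guo, Y. Wu, S. Shamai, S. Verdú, Estimation in Gaussian noise: properties of the minimum mean-square error, *IEEE Trans. Inf. Theory* 57 (2011).
20. H. Kellerer, Duality theorems for marginal problems, *Z. Wahrsch. Verw. Gebiete* 67 (1984).
21. Z. Bai, J. Silverstein, *Spectral Analysis of Large Dimensional Random Matrices*, 2nd ed., Springer, 2010.
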